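\documentclass[oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{tikz-cd}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,linktocpage]{hyperref}
\setlist[enumerate]{label=\textup{\arabic*)}}
\numberwithin{equation}{section}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{ex}[equation]{Example}
\newtheorem{fact}[equation]{Fact}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Hinf}{\mathbb{H}^{\infty}}
\newcommand{\Bub}{\mathcal{B}}
\newcommand{\Pts}{\mathcal{P}}
\newcommand{\Cb}{\mathcal{C}}
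\newcommand{\Fun}{\mathcal{F}}
\newcommand{\Aff}{\mathcal{A}}
\newcommand{\Mod}{\mathcal{M}}
\newcommand{\PM}{\mathcal{Z}}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\NS}{N^1}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\dist}{d}
\DeclareMathOperator{\argcosh}{argcosh}
\DeclareMathOperator{\supp}{supp}

\title{Rigidity of the spaces associated with the Cremona group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The plane Cremona group is studied through its actions on two spaces built from blow-ups: the Picard--Manin hyperbolic space and the blow-up cube complex. We characterise both among the actions of the group. In any action on a complete CAT$(-1)$ space without fixed point at infinity, some point fixed by $\PGL(3)$ is moved at most $\argcosh 2$ by the standard quadratic involution. The bound is sharp, and a real hyperbolic space is extremal exactly when it contains the Picard--Manin space. The blow-up complex is universal among the actions on CAT$(0)$ cube complexes in which $\PGL(3)$ has a bounded orbit. It follows that each such action either is faithful or has a fixed point.
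\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $\kk$ be an algebraically closed field of any characteristic, and let $G=\Bir(\PP^2_{\kk})$ be the plane Cremona group. Much of what is known about $G$ comes from two isometric actions. They are the counterparts of the actions of $\PSL(2,\Z)$ on the Poincar\'e half-plane and on its Bass--Serre tree. This comparison is the thread of \cite{Lo19}, where A.~Lonjou describes the analogue for $G$ of the modular tessellation.

Both spaces are constructed from the geometry of surfaces, so one may ask what place they hold among \emph{all} the actions of $G$ on spaces of the same kind. The modular group is very flexible in this respect. We show that the Cremona group is not.

\subsection*{Generators}
Since $\PSL(2,\Z)$ is the free product of $\Z/2\Z$ and $\Z/3\Z$, an action of this group is a pair of unrelated actions of finite groups. By the Noether--Castelnuovo theorem, an action of $G$ is likewise determined by those of $\PGL(3,\kk)$ and of the involution $\sigma:(x,y)\mapsto(1/x,1/y)$. Here the two are related. Our results come from the relations carried by the del Pezzo surface of degree $6$, which contracts onto two planes and three quadrics.

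To pass from this one surface to the whole group we prove a local form of the Noether--Castelnuovo theorem: the maps which fix a point, and are local isomorphisms there, form a group generated by its linear and quadratic elements (Theorem~\ref{thm_local}). The corresponding statement for the maps preserving a line is due to I.~Hed\'en and S.~Zimmermann \cite{HZ}.

\subsection*{Action on a hyperbolic space}
The modular group acts on the hyperbolic plane as soon as one chooses the centres of two rotations, and these can be taken as far apart as one likes.

The Cremona group acts on an infinite-dimensional hyperbolic space $\Hinf$, a hyperboloid in the Picard--Manin space. This action underlies the Tits alternative \cite{Ca} and the non-simplicity of $G$ \cite{CL,Lo16}. The class $\ell$ of a line is the only point fixed by $\PGL(3,\kk)$, and $\cosh\dist(\ell,g\ell)=\deg g$ for all $g\in G$. For an isometric action of $G$ on any metric space $X$, put
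\[\delta(X)=\inf\{\dist(x,\sigma x)\mid x\in X\text{ is fixed by }\PGL(3,\kk)\}.\]
Thus $\delta(\Hinf)=\argcosh 2$.

\begin{maintheorem}\label{main_hyp}
Let $G$ act by isometries on a complete $\mathrm{CAT}(-1)$ space $X$, without fixed point at infinity.
\begin{enumerate}
\item\label{hyp_ineq} There is a point $x\in X$, fixed by $\PGL(3,\kk)$, such that $\cosh\dist(x,\sigma x)\leq2$. In particular $\delta(X)\leq\delta(\Hinf)$.
\item\label{hyp_eq} Suppose that $X$ is a real hyperbolic space, of any dimension. Then $\delta(X)=\delta(\Hinf)$ if and only if there is an equivariant isometric embedding $\Hinf\to X$.
\end{enumerate}
\end{maintheorem}

No continuity or algebraicity is assumed. So $\Hinf$, and with it the degree of every Cremona map, is the solution of an extremal problem which involves only the group and its generators. The statement has the form of M.~Bourdon's rigidity theorem for rank one lattices \cite{Bo}, with the displacement of one element in place of the Hausdorff dimension.

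Two earlier results are close to it. Y.~Cornulier proved that $G$ fixes a point or an end in any complete real tree \cite[Appendix]{CL}; this is recovered by rescaling the metric in \ref{hyp_ineq}. N.~Monod and P.~Py showed that for $0<t<1$ the function $(\deg g)^t$ also comes from an action on a real hyperbolic space \cite{MP}; thus there are non-trivial actions for which the inequality is strict.

\subsection*{Action on a cube complex}
The second space is the \emph{blow-up complex} $\Cb$ of A.~Lonjou and C.~Urech \cite{LU}. It is a CAT$(0)$ cube complex whose vertices are the smooth projective models of $\PP^2$ and whose edges are the blow-ups of points. Its hyperplanes are indexed by the set $\Pts$ of all points of all models. A map $g$ with $b(g)$ base-points moves the vertex $\PP^2$ by $2b(g)$. Another cubical action, which counts contracted curves, appears in \cite{CC,LU}.

A CAT$(0)$ cube complex $C$ lies naturally in an affine $\ell^1$-space $\Aff(C)$, with one coordinate for each half-space. We call an orbit of hyperplanes \emph{unbounded} if, for a vertex $x$, the number of its members separating $x$ from $gx$ is an unbounded function of $g$.

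\begin{maintheorem}\label{main_cube}
Let $G$ act on a $\mathrm{CAT}(0)$ cube complex $C$, of any dimension, so that $\PGL(3,\kk)$ has a bounded orbit. Then there is an equivariant Lipschitz map from the vertex set of $\Cb$ to $\Aff(C)$. Moreover:
\begin{enumerate}
\item for each vertex $x$ there is a constant $A$ such that $\dist(x,gx)\leq A(b(g)+1)$ for all $g\in G$;
\item the automorphism group of every smooth projective rational surface fixes a point of $C$;
\item there are only finitely many unbounded orbits of hyperplanes, and each is an equivariant quotient of $\Pts$.
\end{enumerate}
\end{maintheorem}

The groups in 2) can contain non-abelian free groups of loxodromic maps, so their fixed point property comes from the way they sit in $G$. In fact it characterises the projectively regularisable subgroups (Corollary~\ref{cor_reg}). The hypothesis on $\PGL(3,\kk)$ is a special case of 2) and cannot be dropped. Over $\CC$ it holds for all measurable actions (Proposition~\ref{prop_meas}).

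\subsection*{Quotients of the Cremona group}
Many proper quotients of the modular group still act on CAT$(0)$ cube complexes without fixed point, for example the hyperbolic triangle groups $(2,3,n)$. The Cremona group also has many quotients, since it is SQ-universal \cite{Lo16}. But its cubical geometry survives in none of them.

\begin{maintheorem}\label{main_quot}
Let $G$ act on a $\mathrm{CAT}(0)$ cube complex, or by isometries on a real space $\ell^q(I)$ with $1<q<\infty$ and $q\neq2$. Suppose that $\PGL(3,\kk)$ has a bounded orbit. Then the action is faithful or has a fixed point.
\end{maintheorem}

We leave two questions open: whether Theorem~\ref{main_quot} holds for Hilbert spaces, and which CAT$(-1)$ spaces other than real hyperbolic ones give equality in Theorem~\ref{main_hyp}.

Section~\ref{sec_prel} fixes notation and Section~\ref{sec_point} proves the local Noether--Castelnuovo theorem. The two parts of Theorem~\ref{main_hyp} are proved in Sections~\ref{sec_cat} and~\ref{sec_real}. Theorems~\ref{main_cube} and~\ref{main_quot} are proved in Section~\ref{sec_cube}.

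\section{Preliminaries}\label{sec_prel}

\subsection{Surfaces and points}
A \emph{surface} is a smooth projective surface with a birational map to $\PP^2$, up to isomorphisms compatible with these maps. All surfaces thus have the same function field $K=\kk(x,y)$. The group $G$ acts on the set of surfaces, and the stabiliser of $S$ is $\Aut(S)$. A \emph{plane} is a surface isomorphic to $\PP^2$. The planes form one orbit.

We identify a closed point $p$ of a surface with its local ring $\mathcal O_p\subset K$, so a point may lie on several surfaces. We write $\Pts$ for the set of all points and $G_p$ for the stabiliser of $p$. For $p\in\PP^2$, the group $G_p$ consists of the maps which are local isomorphisms at $p$ and fix $p$.

The \emph{bubble space} $\Bub(S)\subset\Pts$ is the set of points of the surfaces dominating $S$. We use the following consequences of Zariski's factorisation theorem. One has $\Bub(\Bl_pS)=\Bub(S)\setminus\{p\}$. The base-points of $S\dashrightarrow S'$ form the finite set $\Bub(S)\setminus\Bub(S')$. Each $p\in\Bub(S)$ ends a unique sequence of points which starts on $S$ and in which every further point lies on the exceptional curve of the previous one. We say that $p$ lies \emph{above} the points of this sequence.

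A \emph{Mori fibre space} is a plane, or a Hirzebruch surface with a ruling. A \emph{link} between two of them is the blow-up of a point of a plane or its inverse, an elementary transformation, or the exchange of the two rulings of $\PP^1\times\PP^1$. The Sarkisov algorithm in dimension two only blows up base-points of the map that remains to be factored, and gives the following statement.

\begin{thm}[{\cite[\S2]{Is}, \cite[Chapter 2]{KSC}}]\label{thm_sarkisov}
Any two planes $M$ and $M'$ are joined by a sequence of links $M=S_0\dashrightarrow\cdots\dashrightarrow S_n=M'$ such that the point blown up by $S_i\dashrightarrow S_{i+1}$, if there is one, is a base-point of $S_i\dashrightarrow M'$.
\end{thm}

None of the points blown up is in $\Bub(M')$. Hence, by induction,
\begin{equation}\label{eq_sarkisov}
\Bub(M)\cap\Bub(M')\subset\Bub(S_i)\quad\text{for all }i.
\end{equation}

\begin{lemma}\label{lem_common}
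If a surface $S$ dominates a plane, then every finite set $F$ of points of $S$ is contained in a plane.
\end{lemma}
\begin{proof}
We argue by induction on the number of blow-ups. Write $S=\Bl_rS'$, where $S'$ dominates a plane. The image of $F$ in $S'$, together with $r$, lies on a plane $M$. So $F\subset\Bl_rM$. For general $a,b\in M$, the strict transforms of the sides of the triangle $rab$ avoid $F$. Blow up $a$ and $b$ and contract these three curves. The result is a plane containing $F$.
\end{proof}

\subsection{The Picard--Manin space}
We refer to \cite{Ca,Lo19} for details. Let $\PM_C$ be the direct limit of the real N\'eron--Severi spaces $\NS(S)$ of all surfaces. A plane $M$ defines the class $\ell_M$ of its lines, and a point $p$ defines the class $e_p$ of its exceptional divisor. For each plane $M$, the classes $\ell_M$ and $e_p$, $p\in\Bub(M)$, form an orthogonal basis of $\PM_C$, with $\ell_M^2=1$ and $e_p^2=-1$. The space $\Hinf$ is the positive sheet of the hyperboloid $\{c^2=1\}$ in the $\ell^2$-completion of $\PM_C$. All orbits of $\Aut(M)$ on $\Bub(M)$ are infinite, so $\ell_M$ is its only fixed point in $\Hinf\cup\partial\Hinf$.

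\subsection{The del Pezzo surface of degree 6}\label{sec_hex}
Let $L=\PP^2$ and $L'=\sigma L$. Let $p_1,p_2,p_3$ be the coordinate points of $L$, and put $q_i=\sigma p_i\in L'$. Then
\[\Bub(L)\setminus\Bub(L')=\{p_1,p_2,p_3\},\qquad\Bub(L')\setminus\Bub(L)=\{q_1,q_2,q_3\}.\]
From now on $\{i,j,k\}=\{1,2,3\}$. Blowing up $p_i$ and $p_j$ and contracting the line through them gives a quadric $Q_k\simeq\PP^1\times\PP^1$. The same quadric is obtained from $L'$, $q_i$ and $q_j$:
\[
\begin{tikzcd}[row sep=tiny,column sep=large]
& Q_1 & \\
L\arrow[ur,dashed]\arrow[r,dashed]\arrow[dr,dashed] & Q_2 & L'\arrow[ul,dashed]\arrow[l,dashed]\arrow[dl,dashed]\\
& Q_3 &
\end{tikzcd}
\]
The pencil $\pi_i$ of lines of $L$ through $p_i$ is also the pencil of lines of $L'$ through $q_i$. The rulings of $Q_k$ are $\pi_i$ and $\pi_j$. The group $\mathfrak S_3\subset\Aut(L)$ permutes the indices and commutes with $\sigma$, which fixes each $Q_k$ and each $\pi_i$.

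Let $H_k\subset\Aut(L)$ be the subgroup fixing $p_i$ and $p_j$, and let $H'_k=\sigma H_k\sigma\subset\Aut(L')$. In the affine coordinates $(x,y)$ we have
\[p_3=(0,0),\quad Q_3=\PP^1_x\times\PP^1_y,\quad q_3=(\infty,\infty),\quad H_3=\{(ax+b,cy+d)\}.\]

\begin{lemma}\label{lem_hex}\leavevmode
\begin{enumerate}
\item\label{hex_div} The group $H_k$ has no proper subgroup of finite index.
\item\label{hex_plane} The groups $H_i$ and $H_j$ generate the stabiliser of $p_k$ in $\Aut(L)$. The groups $H_1,H_2,H_3$ generate $\Aut(L)$.
\item\label{hex_quad} The group $H'_k$ is the stabiliser of $p_k$ in $\Aut^\circ(Q_k)=\PGL(2,\kk)^2$, and $\Aut^\circ(Q_k)=H_kH'_kH_k$. The transposition $(ij)$ exchanges the rulings of $Q_k$.
\item\label{hex_pencils} The stabilisers of $\pi_1$ and $\pi_2$ generate $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
The group $H_k$ is generated by its maximal tori, which are divisible. This gives \ref{hex_div}. It is also generated by the diagonal matrices and the elementary matrices of the $k$-th column, which gives \ref{hex_plane}. The coordinates above show that $H_3$ and $H'_3$ are opposite Borel subgroups of $\PGL(2,\kk)^2$, and \ref{hex_quad} follows from the Bruhat decomposition. Finally, the two stabilisers in \ref{hex_pencils} contain between them $H_1$, $H_2$, $H_3$ and $\sigma$.
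\end{proof}

\section{Stabiliser of a point}\label{sec_point}

\begin{thm}\label{thm_local}
The group $G_{p_k}$ is generated by $H_i$, $H_j$ and $H'_k$. Moreover $G$ acts transitively on $\Pts$.
\end{thm}

By symmetry we take $k=3$. Put $o=p_3=(0,0)$ and $H=\langle H_1,H_2,H'_3\rangle\subset G_o$. By Lemma~\ref{lem_hex}, the group $H$ is generated by $\GL(2,\kk)$ and the maps
\[n_\lambda:(x,y)\mapsto\Big(\frac{x}{1+\lambda},\frac{y}{1+\lambda}\Big),\qquad m:(x,y)\mapsto\Big(\frac{x}{1+x},\,y\Big),\]
where $\lambda$ runs over the linear forms in $x,y$.

\begin{lemma}\label{lem_jonq}
An element of $G_o$ which preserves the field $\kk(x)$ or the field $\kk(y)$ belongs to $H$.
\end{lemma}
\begin{proof}
Since $H$ contains the exchange of $x$ and $y$, it is enough to treat $\kk(x)$. After composing with an element of $H'_3$, the map has the form
\[(x,y)\mapsto\Big(x,\frac{ay+b}{cy+d}\Big),\]
with $a,b,c,d$ in $\mathcal O=\kk[x]_{(x)}$, not all divisible by $x$. As the map is a local isomorphism fixing $o$, its second component restricts on $\{x=0\}$ to a non-constant function vanishing at $y=0$. Hence $b\in x\mathcal O$ and $a,d\in\mathcal O^\times$. The map is therefore a product of maps which fix $x$ and send $y$ to
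\[ey\quad(e\in\mathcal O^\times),\qquad y+xf\quad(f\in\mathcal O),\qquad\frac{y}{1+fy}\quad(f\in\mathcal O).\]
For $t\in\kk$, the map $(x/(1+tx),y)$ followed by $n_{-tx}$ is $(x,(1+tx)y)$. The constants and the factors $1+tx$ generate $\mathcal O^\times$, so $H$ contains the first family. It contains the members of the other two families with $f=1$. By conjugation it contains those with $f\in\mathcal O^\times$. These two families are additive in $f$, and every element of $\mathcal O$ is a sum of two units.
\end{proof}

A \emph{chart} at a point $p$ is a pair $(u,v)$ such that $K=\kk(u,v)$ and $\mathcal O_p=\kk[u,v]_{(u,v)}$. Any other chart at $p$ is $h(u,v)$ for a unique $h\in G_o$. We call the two charts \emph{equivalent} if $h\in H$. We have to show that all charts at $o$ are equivalent. By Lemma~\ref{lem_jonq}, two charts at the same point are equivalent whenever a coordinate of the first and a coordinate of the second generate the same field.

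Let $r$ be a point of the exceptional curve of $p$. A chart $(u,v)$ at $p$ is \emph{adapted} to $r$ if $r$ is the direction of the curve $v=0$. In that case $(u,v/u)$ is a chart at $r$. Every class of charts at $p$ contains an adapted chart.

\begin{lemma}\label{lem_lift}
The class of $(u,v/u)$ depends only on $r$ and on the class of the adapted chart $(u,v)$.
\end{lemma}
\begin{proof}
Put $\beta(x,y)=(x,y/x)$. If the differential of $h\in G_o$ at $o$ preserves the line $y=0$, then $\beta h\beta^{-1}\in G_o$. We must show that $h\in H$ implies $\beta h\beta^{-1}\in H$.

Let $H^1$ be the group generated by the $n_\lambda$ and the $\GL(2,\kk)$-conjugates of $m$. Its elements are tangent to the identity, and $H=H^1\rtimes\GL(2,\kk)$. So $h$ is the product of an element of $H^1$ and a linear map preserving the line $y=0$. It suffices to treat such linear maps and the generators of $H^1$.

Linear maps and the $n_\lambda$ preserve $\kk(y/x)$. Their conjugates by $\beta$ preserve $\kk(y)$, and Lemma~\ref{lem_jonq} applies. A linear conjugate of $m$ preserves $\kk(\lambda)$ and $\kk(\mu)$ for two independent linear forms $\lambda,\mu$. One of them is not a multiple of $y$. After conjugating by a linear map preserving the line $y=0$, we may assume that this one is $x$. The conjugate by $\beta$ then preserves $\kk(x)$, and Lemma~\ref{lem_jonq} applies again.
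\end{proof}

For a Mori fibre space $S$ and $p\in\Bub(S)$, we now define a class $[S,p]$ of charts at $p$.
\begin{itemize}
\item If $S$ is a plane and $p\in S$, take affine coordinates centred at $p$.
\item If $S$ is ruled and $p\in S$, take a chart $(u,v)$ such that $\kk(u)$ is the function field of the base. The class is well defined by Lemma~\ref{lem_jonq}.
\item If $p$ lies above a point $\bar p\in S$, lift $[S,\bar p]$ by Lemma~\ref{lem_lift} along the sequence of points leading from $\bar p$ to $p$.
\end{itemize}

\begin{lemma}\label{lem_link}
If $S\dashrightarrow S'$ is a link and $p\in\Bub(S)\cap\Bub(S')$, then $[S,p]=[S',p]$.
\end{lemma}
\begin{proof}
Let $W$ be the minimal resolution of the link, so that $\Bub(W)=\Bub(S)\cap\Bub(S')$. The sequences leading to $p$ from $S$ and from $S'$ both pass through the point of $W$ below $p$. We may therefore assume $p\in W$. The exchange of rulings only exchanges the two coordinates. Two cases remain.

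Suppose that $S$ is a plane and $S'=W=\Bl_rS$. If $p$ is not on the exceptional curve, choose affine coordinates $(u,v)$ centred at $p$ in which the lines through $r$ are the level sets of $u$. This chart represents both classes. If $p$ is on the exceptional curve, choose affine coordinates $(u,v)$ centred at $r$ and adapted to $p$. Then $(u,v/u)$ represents $[S,p]$. It also represents $[S',p]$, since $v/u$ defines the ruling of $S'$.

Suppose now that the link is an elementary transformation. Let $E\cup E'$ be the singular fibre of $W$, where $E$ is contracted in $S$ and $E'$ in $S'$. Let $u$ be a coordinate on the base which vanishes at $p$. If $p\notin E$, then $[S,p]$ contains a chart with first coordinate $u$. This is also true if $p\in E\setminus E'$: then $p$ is a direction transverse to the fibre of $S$, so there is an adapted chart $(u,v)$, which lifts to $(u,v/u)$. The same holds for $S'$. By Lemma~\ref{lem_jonq} the two classes agree, except perhaps when $p=E\cap E'$.

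In this last case let $(u,v)$ be base and fibre coordinates centred at the point of $S$ which is blown up, and put $v'=u/v$. Then $(u,v')$ are such coordinates at the point of $S'$ which is blown up. On both sides $p$ is the direction of the fibre $u=0$. The adapted charts $(v,u)$ and $(v',u)$ lift to $(v,v')$ and $(v',v)$, which are equivalent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_local}]
Two charts at $o$ are affine coordinates on two planes $M$ and $M'$ containing $o$. Join these planes as in Theorem~\ref{thm_sarkisov}. By \eqref{eq_sarkisov} and Lemma~\ref{lem_link} we have $[M,o]=[M',o]$. Hence $H=G_o$.

Every surface dominates a Mori fibre space, so every point has a chart by the construction above. Thus every point lies on a plane, and $G$ is transitive on $\Pts$.
\end{proof}

\section{Actions on CAT\texorpdfstring{$(-1)$}{(-1)} spaces}\label{sec_cat}

In this section $G$ acts by isometries on a complete CAT$(-1)$ space $X$, without fixed point in $\partial X$.

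\subsection{Convex functions}
Let $\Fun$ be the set of functions $F:X\to(0,\infty)$ such that $\log F$ is $1$-Lipschitz and
\begin{equation}\label{eq_convex}
F(y_s)\sinh a\leq F(y_0)\sinh(a-s)+F(y_a)\sinh s\qquad(0\leq s\leq a)
\end{equation}
for every unit speed geodesic $(y_s)_{0\leq s\leq a}$. This set is stable under sums and positive multiples. It is also stable under suprema and pointwise limits of nets, provided these are finite and positive.

The CAT$(-1)$ inequality says that $\cosh\dist(\cdot,x)\in\Fun$ for all $x\in X$. If $h_\xi$ is a Busemann function of $\xi\in\partial X$, then $e^{h_\xi}$ is a limit of multiples of such functions, so it is in $\Fun$ too. We call \emph{elementary} the positive multiples of $\cosh\dist(\cdot,x)$ and of $e^{h_\xi}$, and we call $x$ or $\xi$ their \emph{centre}.

\begin{lemma}\label{lem_min}
If $F\in\Fun$ and $\inf F>0$, then $F$ attains its minimum at a unique point $z$, and $F(y)\geq F(z)\cosh\dist(y,z)$ for all $y\in X$.
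\end{lemma}
\begin{proof}
Taking $s=a/2$ in \eqref{eq_convex} gives $2\cosh(a/2)\inf F\leq F(y_0)+F(y_a)$. So minimising sequences are Cauchy, and the minimum is attained at a unique point $z$. Now take $y_0=z$ and $y_a=y$. Since $F(y_s)\geq F(z)$, we get
\[F(z)\big(\sinh a-\sinh(a-s)\big)\leq F(y)\sinh s.\]
Divide by $s$ and let $s\to0$.
\end{proof}

\subsection{The Jonqui\`eres group}
The stabiliser of the pencil $\{x=\text{constant}\}$ is the Jonqui\`eres group $J=\PGL(2,\kk(x))\rtimes\PGL(2,\kk)$. We use three standard facts on a group of isometries of $X$; see \cite[II.2.8]{BH} and \cite[\S3.A]{CCMT}. If its orbits are bounded, it fixes a point. If they are unbounded and no element is loxodromic, it has exactly one finite orbit in $\partial X$, and this orbit is a single point. If they are unbounded and the group is solvable, it has a finite orbit in $\partial X$.

\begin{prop}\label{prop_jonq}
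The group $J$ preserves an elementary function.
\end{prop}
\begin{proof}
Let $T\simeq\kk(x)^*$ be the group of maps $(x,t(x)y)$, and let $U\simeq\kk(x)$ be the group of maps $(x,y+f(x))$.

Suppose that $T$ contains a loxodromic element. As $T$ is abelian, it acts by translations on the axis of this element, through a non-zero homomorphism $\chi:\kk(x)^*\to\R$. The normaliser of $T$ preserves this axis. The factor $\PGL(2,\kk)$ is perfect, so it acts trivially on the axis, and $\chi$ is $\PGL(2,\kk)$-invariant. Every rational function of degree one lies in the same orbit as its reciprocal, so $\chi$ vanishes on it. These functions generate $\kk(x)^*$, a contradiction. Hence $T$ has no loxodromic element.

Suppose that $T$ has bounded orbits. Every non-trivial element of $U$ is conjugate under $T$ to $(x,y+1)$, so $U$ has bounded orbits. By the Bruhat decomposition, so does $\PGL(2,\kk(x))$. The factor $\PGL(2,\kk)$ is conjugate in $G$ to a subgroup of $\PGL(2,\kk(x))$. Thus $J$ has bounded orbits and fixes a point, which proves the proposition in this case.

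Otherwise $T$ has a unique finite orbit $\{\xi\}$ in $\partial X$. The normaliser of $T$ fixes $\xi$. The solvable group $U\rtimes T$ has a finite orbit in $\partial X$, which must be $\{\xi\}$. Since $J$ is generated by $U$ and by elements normalising $T$, it fixes $\xi$. It then changes $h_\xi$ by a homomorphism $J\to\R$. This homomorphism is zero, because $\PGL(2)$ of a field has torsion abelianisation.
\end{proof}

Fix such a function and transport it by $G$. We obtain an equivariant family of elementary functions $\varphi_\pi$, indexed by the pencils of lines of all planes. For $p\in L$ we write $\varphi_p$ for the function of the pencil through $p$, and we put $\varphi_i=\varphi_{\pi_i}$.

\subsection{The inequality}
\begin{proof}[Proof of Theorem~\ref{main_hyp}, \ref{hyp_ineq}]
We first construct a point $z$ fixed by $\sigma$, and then a point fixed by $\Aut(L)$ close to it.

The function $\varphi_1+\varphi_2$ has a positive infimum. This is clear if the centres are in $X$. If they are in $\partial X$, they are distinct by Lemma~\ref{lem_hex},~\ref{hex_pencils}. The sum of the two Busemann functions is then bounded below, which gives the claim.

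Let $m_k$ be the point where $\varphi_i+\varphi_j$ is minimal. The group $\mathfrak S_3$ permutes $m_1,m_2,m_3$, and $\sigma$ fixes each of them. We multiply all the $\varphi_\pi$ by one constant so that $\varphi_i(m_k)=1$ for $i\neq k$, and we put $c=\varphi_k(m_k)$. Lemma~\ref{lem_min} gives
\begin{equation}\label{eq_pair}
\varphi_i+\varphi_j\geq2\cosh\dist(\cdot,m_k).
\end{equation}
The group $H_k$ fixes $m_k$ and is transitive on the complement of the line $p_ip_j$. So if $\Omega\subset L$ is the complement of the coordinate triangle, then
\begin{equation}\label{eq_general}
\varphi_p(m_k)=c\quad\text{for all }p\in\Omega\text{ and all }k.
\end{equation}

Let $z$ be the point where $\sum_k\cosh\dist(\cdot,m_k)$ is minimal. It is fixed by $\sigma$ and by $\mathfrak S_3$, so $t=\dist(z,m_k)$ does not depend on $k$. For every elementary function $F$ we have
\begin{equation}\label{eq_mean}
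F(m_1)+F(m_2)+F(m_3)\geq3F(z)\cosh t.
\end{equation}
Indeed, for $F=\cosh\dist(\cdot,y)$ this is Lemma~\ref{lem_min} applied to $\sum_k\cosh\dist(\cdot,m_k)$ at the point $y$. The other elementary functions are limits of multiples of these.

\begin{fact}\label{fact_bound}
We have $c\leq\frac32\cosh^2t$.
\end{fact}
\begin{proof}
Put $\tau=\tanh t$. Since $\log\varphi_3$ is $1$-Lipschitz, \eqref{eq_mean} gives
\[c=\varphi_3(m_3)\leq e^t\varphi_3(z)\leq\frac{e^t}{\cosh t}\cdot\frac{2+c}{3}=\frac{(1+\tau)(2+c)}{3}.\]
Thus $c\leq2(1+\tau)/(2-\tau)$, and
\[\frac{c}{\cosh^2t}\leq\frac{2(1+\tau)(1-\tau^2)}{2-\tau}=\frac32-\frac{(2\tau-1)^2(2+\tau)}{2(2-\tau)}\leq\frac32.\qedhere\]
\end{proof}

\begin{fact}\label{fact_centre}
There is a point $x$ fixed by $\Aut(L)$ with $\cosh^2\dist(x,z)\leq c/\cosh^2t$.
\end{fact}
\begin{proof}
We take an asymptotic centre with respect to the Zariski topology. Put
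\[\rho(y)=\inf_V\,\sup_{p\in V}\varphi_p(y),\]
where $V$ runs over the non-empty open subsets of $L$. This function is invariant under $\Aut(L)$. By \eqref{eq_general} and \eqref{eq_mean} we have $\varphi_p(z)\leq c/\cosh t$ for all $p\in\Omega$. So the suprema over $V\subset\Omega$ belong to $\Fun$, and $\rho(z)\leq c/\cosh t$. By \eqref{eq_pair} and the $2$-transitivity of $\Aut(L)$, we have $\varphi_p+\varphi_{p'}\geq2$ whenever $p\neq p'$. Hence $\rho\geq1$ and $\rho\in\Fun$.

Let $x$ be the point where $\rho$ is minimal. It is fixed by $\Aut(L)$. So $\varphi_p(x)$ does not depend on $p$, and equals $\rho(x)$. By \eqref{eq_pair} and \eqref{eq_mean},
\[3\rho(x)=\sum_k\varphi_k(x)\geq\sum_k\cosh\dist(x,m_k)\geq3\cosh t\,\cosh\dist(x,z).\]
Lemma~\ref{lem_min} now gives
\[\frac{c}{\cosh t}\geq\rho(z)\geq\rho(x)\cosh\dist(x,z)\geq\cosh t\,\cosh^2\dist(x,z).\qedhere\]
\end{proof}

The two facts give $\cosh^2\dist(x,z)\leq3/2$. Since $\sigma$ fixes $z$, we conclude that
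\[\cosh\dist(x,\sigma x)\leq\cosh\big(2\dist(x,z)\big)=2\cosh^2\dist(x,z)-1\leq2.\qedhere\]
\end{proof}

\begin{rmk}
If $X$ is CAT$(\kappa)$ with $\kappa<0$, rescaling gives $\delta(X)\leq\argcosh(2)/\sqrt{-\kappa}$. If $X$ is a complete real tree, then $\delta(X)=0$. The fixed sets of $\PGL(3,\kk)$ and of $\sigma$ are then closed subtrees at distance zero, so they meet. This is the result of Cornulier quoted in the introduction.
\end{rmk}

\section{Actions on real hyperbolic spaces}\label{sec_real}

We now assume that $X$ is a real hyperbolic space. It is the positive sheet of the hyperboloid $\{w^2=1\}$ in a space $V=\R\oplus\mathcal H$, where $\mathcal H$ is a real Hilbert space and $(a,h)^2=a^2-\|h\|^2$. Isometries of $X$ are restrictions of linear isometries of $V$. The elementary functions are the maps $y\mapsto y\cdot f$, where $f$ is a non-zero vector of the closed positive cone. Two such vectors satisfy the reverse Cauchy--Schwarz inequality $f\cdot f'\geq\sqrt{f^2f'^2}$, with equality only if they are proportional.

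\begin{proof}[Proof of Theorem~\ref{main_hyp}, \ref{hyp_eq}]
Suppose that $\Hinf$ embeds equivariantly in $X$. The projection $X\to\Hinf$ is equivariant and $1$-Lipschitz, so $\delta(X)\geq\delta(\Hinf)$. Equality follows from \ref{hyp_ineq}.

Conversely, suppose that $\delta(X)=\argcosh2$. Proposition~\ref{prop_jonq} gives an equivariant family of vectors $f_\pi$ in the closed positive cone. For a plane $M$ and $p\in M$, write $f_{M,p}$ for the vector of the pencil of lines through $p$. Put $f_i=f_{\pi_i}$ and $s=f_i^2\geq0$. The group $G$ has no fixed point in $X\cup\partial X$, so $f_1$ and $f_2$ are not proportional, by Lemma~\ref{lem_hex},~\ref{hex_pencils}. Hence $f_1\cdot f_2>s$. After rescaling we have $s<1$ and
\[f_{M,p}\cdot f_{M,p'}=1\quad\text{for all distinct }p,p'\in M.\]

For a non-empty finite set $A\subset M$, let $a_A$ be the average of the $f_{M,p}$ over $p\in A$. Then
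\[a_A\cdot a_{A'}=1-(1-s)\frac{|A\cap A'|}{|A|\,|A'|}.\]
This tends to $1$ as $|A|,|A'|\to\infty$. So the points $a_A/\sqrt{a_A^2}$ of $X$ satisfy the Cauchy condition, and $a_A$ converges to a point $\hat\ell_M\in X$. The map $M\mapsto\hat\ell_M$ is equivariant, and $\hat\ell_M\cdot f_{M,p}=1$ for all $p\in M$.

\begin{fact}\label{fact_linear}
We have $s=0$ and $\hat\ell_L+\hat\ell_{L'}=f_1+f_2+f_3$.
\end{fact}
\begin{proof}
Let $w$ be the left-hand side and $f$ the right-hand side. The $\pi_i$ are pencils of lines in both $L$ and $L'$, so $w\cdot f=6$. Also $f^2=6+3s$. The point $\hat\ell_L$ is fixed by $\Aut(L)$ and $\hat\ell_{L'}=\sigma\hat\ell_L$. Our hypothesis therefore gives $\hat\ell_L\cdot\hat\ell_{L'}\geq2$, that is, $w^2\geq6$. Hence
\[36=(w\cdot f)^2\geq w^2f^2\geq6(6+3s).\]
So $s=0$ and $w^2=f^2=6$, and the vectors $w$ and $f$ are proportional. They are thus equal.
\end{proof}

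\begin{fact}\label{fact_points}
There is an equivariant map $p\mapsto\hat e_p$ from $\Pts$ to $V$ such that $\hat e_p=\hat\ell_M-f_{M,p}$ for every plane $M$ containing $p$.
\end{fact}
\begin{proof}
By Fact~\ref{fact_linear} we have $\hat\ell_L-f_3=f_1+f_2-\hat\ell_{L'}$. The left-hand side is fixed by $H_1$ and $H_2$. The right-hand side is fixed by $H'_3$. By Theorem~\ref{thm_local} this vector is fixed by $G_{p_3}$, so we may put $\hat e_{gp_3}=g(\hat\ell_L-f_3)$ for $g\in G$. The formula holds because $G$ is transitive on the pairs $(M,p)$.
\end{proof}

For distinct points $p,p'$ of a plane $M$, this formula gives
\begin{equation}\label{eq_orth}
\hat e_p^{\,2}=-1,\qquad\hat\ell_M\cdot\hat e_p=0,\qquad\hat e_p\cdot\hat e_{p'}=0.
\end{equation}
Let $\Phi:\PM_C\to V$ be the linear map with $\Phi(\ell_L)=\hat\ell_L$ and $\Phi(e_p)=\hat e_p$ for $p\in\Bub(L)$. It commutes with $\Aut(L)$. By Facts~\ref{fact_linear} and~\ref{fact_points},
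\[\hat\ell_{L'}=2\hat\ell_L-\hat e_{p_1}-\hat e_{p_2}-\hat e_{p_3},\qquad\hat e_{q_k}=\hat\ell_{L'}-f_k=\hat\ell_L-\hat e_{p_i}-\hat e_{p_j}.\]
The same relations hold in $\PM_C$, and the remaining points of $\Bub(L')$ belong to $\Bub(L)$. So $\Phi$ commutes with $\sigma$, and hence with $G$. In particular $\Phi(\ell_M)=\hat\ell_M$ and $\Phi(e_p)=\hat e_p$ for all planes $M$ and all $p\in\Pts$.

\begin{fact}\label{fact_orth}
If $p$ is a point of a surface $S$, then $\hat e_p$ is orthogonal to $\Phi(\NS(S))$.
\end{fact}
\begin{proof}
Let $M$ be a plane containing $p$. After blowing up $S$ away from $p$, we may assume that $S$ dominates $M$. Then $\NS(S)$ is spanned by $\ell_M$ and the $e_r$ with $r\in\Bub(M)\setminus\Bub(S)$. Such a point $r$ lies above a point of $M$ different from $p$. So $r$ and $p$ are distinct points of some surface dominating $M$. By Lemma~\ref{lem_common} they lie on a common plane, and \eqref{eq_orth} applies.
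\end{proof}

Each $p\in\Bub(L)$ lies on a surface dominating $L$, so $\hat\ell_L\cdot\hat e_p=0$. Let $r\neq p$ be another point of $\Bub(L)$. Exchanging them if necessary, we may assume that $r$ does not lie above $p$. Then some surface $S$ contains $p$ and satisfies $e_r\in\NS(S)$, so $\hat e_r\cdot\hat e_p=0$. Thus $\Phi$ preserves the intersection form. It extends to the completion of $\PM_C$ and restricts to an equivariant isometric embedding $\Hinf\to X$.
\end{proof}

\section{Actions on cube complexes}\label{sec_cube}

\subsection{Affine actions}
Let $D$ be a $G$-set. Let $\Mod$ be either the group $\Z^{(D)}$ of finitely supported functions $D\to\Z$, with the $\ell^1$-norm, or the space $\ell^q(D)$ with $1<q<\infty$. An \emph{affine $G$-space} over $\Mod$ is a $G$-set $\Aff$ with a simply transitive action of $\Mod$ such that $g(a+u)=ga+gu$. It inherits an invariant metric from $\Mod$.

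A subgroup with a bounded orbit in $\Aff$ has a fixed point. For $\ell^q(D)$ this follows from uniform convexity. For $\Z^{(D)}$, choose $a\in\Aff$. The subgroup fixes a point $a+\xi$ with $\xi\in\ell^2(D)$. Rounding commutes with permutations of $D$ and with integral translations, so it also fixes $a+\lfloor\xi+\frac12\rfloor\in\Aff$.

\begin{thm}\label{thm_affine}
Let $\Aff$ be an affine $G$-space over $\Mod$ in which $\Aut(L)$ has a bounded orbit. There are equivariant maps $v:\{\text{surfaces}\}\to\Aff$ and $\alpha:\Pts\to\Mod$ such that, for all surfaces $S$ and $S'$,
\begin{equation}\label{eq_cocycle}
v(S')-v(S)=\sum_{p\in\Bub(S)\setminus\Bub(S')}\alpha(p)-\sum_{p\in\Bub(S')\setminus\Bub(S)}\alpha(p).
\end{equation}
Moreover $G_p$ fixes every element of the support of $\alpha(p)$.
\end{thm}

\begin{proof}
Choose $a\in\Aff$ fixed by $\Aut(L)$. The groups $H_3$ and $H'_3$ have bounded orbits. By Lemma~\ref{lem_hex},~\ref{hex_quad}, so does $\Aut(Q_3)$, which therefore fixes some $a_3\in\Aff$. The function $u_3=a_3-a\in\Mod$ is invariant under $H_3$ and the transposition $(12)$.

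\begin{fact}\label{fact_normal}
We may choose $a$ and $a_3$ so that no element of $\supp u_3$ is fixed by $\Aut(L)$ or by $\Aut^\circ(Q_3)$.
\end{fact}
\begin{proof}
First add to $a$ the restriction of $u_3$ to the fixed set of $\Aut(L)$ in $D$. Then subtract from $a_3$ the restriction of the new $u_3$ to the fixed set of $\Aut^\circ(Q_3)$. The first restriction is invariant under $\Aut(L)$. The second is invariant under $\Aut^\circ(Q_3)$ and $(12)$, hence under $\Aut(Q_3)$.
\end{proof}

Using $\mathfrak S_3$, we transport $a_3$ to points $a_k$ fixed by $\Aut(Q_k)$, and in particular by $\sigma$. Put
\[u_k=a_k-a,\qquad w=\sigma a-a,\qquad\Sigma_k=\supp u_k,\qquad\Sigma'_k=\sigma\Sigma_k.\]
Then $w$ is invariant under $\mathfrak S_3$, we have $\sigma w=-w$, and
\begin{equation}\label{eq_three}
w=u_k-\sigma u_k\quad\text{for }k=1,2,3.
\end{equation}

\begin{fact}\label{fact_fixed}
The group $H_k$ fixes every element of $\Sigma_k$, and $H'_k$ fixes every element of $\Sigma'_k$.
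\end{fact}
\begin{proof}
The function $u_k$ is invariant under $H_k$ and takes each non-zero value finitely many times. So $H_k$ has finite orbits in $\Sigma_k$. These are points, by Lemma~\ref{lem_hex},~\ref{hex_div}. Conjugating by $\sigma$ gives the second assertion.
\end{proof}

\begin{fact}\label{fact_six}
Put $D_k=\Sigma_i\cap\Sigma_j\cap\Sigma'_k$. The support of $w$ is the disjoint union of the six sets $D_k$ and $\sigma D_k$.
\end{fact}
\begin{proof}
An element of $\Sigma_k\cap\Sigma'_k$ would be fixed by $H_k$ and $H'_k$, hence by $\Aut^\circ(Q_k)$. Fact~\ref{fact_normal} excludes this. By \eqref{eq_three}, the support of $w$ is therefore the disjoint union of $\Sigma_k$ and $\Sigma'_k$, for each $k$. These three partitions cut it into eight pieces. An element of $\Sigma_1\cap\Sigma_2\cap\Sigma_3$ would be fixed by $\Aut(L)$, which is also excluded. So this piece and its image under $\sigma$ are empty. The other six are those of the statement.
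\end{proof}

Every element of $D_k$ is fixed by $H_i$, $H_j$ and $H'_k$. By Theorem~\ref{thm_local} it is fixed by $G_{p_k}$. So there is a unique equivariant map $\alpha:\Pts\to\Mod$ with $\alpha(p_3)=w|_{D_3}$, and it satisfies the last assertion of the theorem. Applying $\mathfrak S_3$ and $\sigma$ gives $\alpha(p_k)=w|_{D_k}$ and $\alpha(q_k)=-w|_{\sigma D_k}$. Fact~\ref{fact_six} now reads
\begin{equation}\label{eq_sigma}
\sigma a-a=\sum_k\alpha(p_k)-\sum_k\alpha(q_k).
\end{equation}

The right-hand side of \eqref{eq_cocycle} is additive along chains of surfaces. So there is a unique map $v$ satisfying \eqref{eq_cocycle} with $v(L)=a$. This right-hand side is also equivariant. Hence an element $g\in G$ commutes with $v$ as soon as $v(gL)=ga$. This holds for $g\in\Aut(L)$, and it holds for $g=\sigma$ by \eqref{eq_sigma}. So it holds for all $g\in G$.
\end{proof}

\subsection{Comparison with the blow-up complex}
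Let $G$ act on a CAT$(0)$ cube complex $C$, and let $D$ be the set of its half-spaces. For a vertex $x$, let $\mathbf 1_x:D\to\Z$ be the indicator function of the set of half-spaces containing $x$. The combinatorial distance satisfies $\|\mathbf 1_x-\mathbf 1_y\|_1=2\dist(x,y)$. So $\Aff(C)=\mathbf 1_x+\Z^{(D)}$ does not depend on $x$ and is an affine $G$-space. Recall that a group with a bounded orbit in $C$ fixes a point of $C$ \cite[Theorem 11.9]{Ro}.

\begin{proof}[Proof of Theorem~\ref{main_cube}]
Apply Theorem~\ref{thm_affine} to $\Aff(C)$. As $G$ is transitive on $\Pts$, the number $A_0=\|\alpha(p)\|_1$ does not depend on $p$. So $v$ is $A_0$-Lipschitz on the vertex set of $\Cb$. For a vertex $x$, put $\varepsilon=\mathbf 1_x-v(L)$. Then
\begin{equation}\label{eq_error}
\mathbf 1_{gx}-\mathbf 1_x=\big(v(gL)-v(L)\big)+(g\varepsilon-\varepsilon).
\end{equation}
Since $g$ and $g^{-1}$ both have $b(g)$ base-points, we get $\dist(x,gx)\leq A_0b(g)+\|\varepsilon\|_1$. This is 1).

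The group $\Aut(S)$ fixes $v(S)$. So it has bounded orbits in $\Aff(C)$, and hence in $C$. This gives 2).

Consider an orbit of hyperplanes, none of which bounds a half-space in the support of $\alpha(p_3)$. All the $\alpha(p)$ vanish on the corresponding half-spaces, so this orbit is not unbounded, by \eqref{eq_cocycle} and \eqref{eq_error}. As $\alpha(p_3)$ has finite support, only finitely many orbits remain. Each of them contains a hyperplane preserved by $G_{p_3}$, and is thus a quotient of $G/G_{p_3}=\Pts$. This is 3).
\end{proof}

\begin{ex}
The quotients in 3) can be proper. The set of curves of $\PP^2$ is commensurated by $G$ inside the set of curves of all surfaces \cite{CC}. For the associated affine space, $v(S)$ is the indicator function of the set of curves of $S$, and $\alpha(p)$ is that of the exceptional curve of $p$. Different points, on different surfaces, can have the same exceptional curve.
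\end{ex}

A subgroup of $G$ is \emph{projectively regularisable} if it is contained in $\Aut(S)$ for some surface $S$. These are exactly the subgroups with a bounded orbit in $\Cb$ \cite{LU}. Hence:

\begin{cor}\label{cor_reg}
A subgroup of $G$ is projectively regularisable if and only if it fixes a point in every action of $G$ on a $\mathrm{CAT}(0)$ cube complex in which $\PGL(3,\kk)$ fixes a point.
\end{cor}

For a variety $Y$ of any dimension, $\Bir(Y)$ acts on a CAT$(0)$ cube complex $\Cb^0(Y)$. The subgroups with a bounded orbit in it are the \emph{pseudo-regularisable} ones, that is, those which act on some model of $Y$, not necessarily projective, by isomorphisms in codimension one \cite{CC,LU}. Hence:

\begin{cor}
Let $\psi:G\to\Bir(Y)$ be a homomorphism. If $\psi(\PGL(3,\kk))$ is pseudo-regularisable, then so is $\psi(\Aut(S))$ for every surface $S$.
\end{cor}

\subsection{Normal subgroups}
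\begin{proof}[Proof of Theorem~\ref{main_quot}]
For a cube complex $C$ we use $\Aff(C)$. For $\ell^q(I)$, isometries are affine by the Mazur--Ulam theorem. Since $q\neq2$, their linear parts permute the set $D$ of basis vectors and their opposites, by the Banach--Lamperti theorem. We identify $\ell^q(I)$ with the odd functions in $\ell^q(D)$, and extend the action to $\ell^q(D)$ with the same cocycle. In both cases Theorem~\ref{thm_affine} applies, and it suffices to show that a non-faithful action has bounded orbits.

Let $n\neq\mathrm{id}$ act trivially. For a general $p\in L$, the point $np$ lies on $L$ and differs from $p$. Moreover $\alpha(np)=n\alpha(p)=\alpha(p)$. Since $\Aut(L)$ is $2$-transitive on $L$, the map $\alpha$ is constant on $L$. It is therefore constant on each plane. Any two planes have a common point, and every point lies on a plane. So $\alpha$ is constant on $\Pts$.

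For $S=L$ and $S'=gL$, the two sums in \eqref{eq_cocycle} have the same number of terms. Hence $gv(L)=v(gL)=v(L)$ for all $g\in G$, and the orbits are bounded.
\end{proof}

\subsection{The hypothesis on \texorpdfstring{$\PGL(3,\kk)$}{PGL(3,k)}}
The field $\kk$ is the union of a strictly increasing sequence of subfields. As observed in \cite[Appendix]{CL}, this gives an action of $G$ on a tree without fixed point. In it $\PGL(3,\kk)$ has unbounded orbits, so Theorem~\ref{main_cube} needs its hypothesis. Over $\CC$, actions which fail the hypothesis are not even measurable.

\begin{prop}\label{prop_meas}
Let $\PGL(3,\CC)$ act on a $\mathrm{CAT}(0)$ cube complex, and let $x$ be a vertex. If $g\mapsto\dist(x,gx)$ is Haar measurable, then it is bounded.
\end{prop}
\begin{proof}
This function is symmetric and subadditive, and it is bounded on a set of positive measure. By Steinhaus's theorem it is bounded near the identity, and hence on compact sets.

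The group $\Lambda=\EL_3(\Z[T])$ is generated by the finite set $F$ of elementary matrices with off-diagonal entry $1$ or $T$, and it has property (T) \cite{EJ}. So there is a constant $R$ such that $\|\gamma(g)\|\leq R\max_{f\in F}\|\gamma(f)\|$ for all $g\in\Lambda$ and all cocycles $\gamma$ of orthogonal representations of $\Lambda$. Apply this to the cocycle $g\mapsto\mathbf 1_{gx}-\mathbf 1_x\in\ell^2(D)$, composed with the specialisations $T\mapsto t$ for $|t|\leq1$. Every complex number is an integer multiple of such a $t$. So $\dist(x,gx)$ is bounded on the set of all elementary matrices. Every element of $\PGL(3,\CC)$ is a product of a bounded number of these.
\end{proof}

\end{document}
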